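\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Kolmogorov equations with supercritical drift]{A Harnack inequality for degenerate Kolmogorov equations with supercritical H\"older drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local boundedness and a Harnack inequality for Kolmogorov equations of any step with measurable diffusion coefficients, when the transport field has bounded divergence and is only H\"older continuous in the degenerate variables. The admissible exponents lie below those dictated by scaling, and no smallness is required. For the kinetic equation $\partial_tu+\langle v+U(x,t),D_xu\rangle=\dv_v(AD_vu)$ the result covers every incompressible $U\in L^\infty_tC^\alpha_x$ with $\alpha>0$, whereas the scaling threshold is $\alpha=1/3$. The inequality fails for $\alpha=0$, and for $\alpha<1/3$ it holds even though solutions may be discontinuous. The proof combines a Sobolev inequality for transport fields without a flow with an expansion of positivity for the logarithm of the solution.
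\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper deals with the De Giorgi--Nash--Moser theory for the equation of Kolmogorov type
\begin{equation}\label{eq}
Yu=\dv_0\big(A(x,t)D_0u\big)+\langle b(x,t),D_0u\rangle,\qquad Y:=\partial_t+\sum_{j=1}^\kappa\langle F_j(x,t),D_j\rangle,
\end{equation}
when the transport field is too rough to be treated as a perturbation. Here $x=(x_0,\dots,x_\kappa)\in\R^N$, with $x_j\in\R^{m_j}$ and $\kappa\ge1$. We write $D_j$, $\dv_j$ for the gradient and the divergence in $x_j$, and $D$, $\dv$ for those in $x$. Each block $\R^{m_j}$ is regarded as a subspace of $\R^N$, and $F=(0,F_1,\dots,F_\kappa)$. We fix $0<\lambda\le\Lambda$ and $\theta\in(0,\frac12]$, and make the following assumptions for all $(x,t)\in\R^{N+1}$.

\begin{itemize}
\item[\textbf{(H1)}] $A$ and $b$ are measurable, $|A|\le\Lambda$, $|b|\le\Lambda$, and $\langle A\xi,\xi\rangle\ge\lambda|\xi|^2$ for $\xi\in\R^{m_0}$.
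\end{itemize}

The diffusion acts on $x_0$ only. It reaches the other variables through the next condition, which replaces H\"ormander's condition and involves no derivatives.

\begin{itemize}
\item[\textbf{(H2)}] $F_j$ is measurable and independent of $x_0,\dots,x_{j-2}$. For every unit vector $\xi\in\R^{m_j}$ there is a unit vector $e\in\R^{m_{j-1}}$, independent of $(x,t)$, such that
\[
\langle F_j(x+se,t)-F_j(x,t),\xi\rangle\ge\lambda s\qquad\text{for all }s>0.
\]
\end{itemize}

By the separation theorem, this inequality holds with some $\lambda>0$ if $F_j$ is $C^1$ in $x_{j-1}$ and $D_{j-1}F_j$ takes its values in a compact convex set of surjective matrices. Our last assumption concerns the regularity and the compressibility of $F$.

\begin{itemize}
\item[\textbf{(H3)}] $|F(0,t)|\le\Lambda$, the distribution $\dv F$ is a function with $|\dv F|\le\Lambda$, and
\[
|F_j(x+y,t)-F_j(x,t)|\le\Lambda\sum_{i=j-1}^\kappa\max\big\{|y_i|,|y_i|^{\beta_{ji}}\big\},\qquad\beta_{ji}:=\frac{j-1+\theta}{i+\theta}.
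\]
\end{itemize}

Thus $F_j$ is Lipschitz continuous in $x_{j-1}$. Since $\theta$ may be arbitrarily small, any H\"older exponent larger than $(j-1)/i$ is admissible in the variable $x_i$, $i\ge j$. The scaling of \eqref{eq} singles out the value $\theta=\frac12$, and the range $\theta<\frac12$ is supercritical. The model case is
\begin{equation}\label{kin}
\partial_tu+\langle v+U(x,t),D_xu\rangle=\dv_v(AD_vu),\qquad(v,x)\in\R^m\times\R^m,\quad\dv_xU=0,
\end{equation}
which describes particles with a diffusing velocity carried by an incompressible flow. It satisfies \textbf{(H2)}--\textbf{(H3)} whenever $U\in L^\infty_tC^\alpha_x$ for some $\alpha>0$, and $\theta=\frac12$ corresponds to $\alpha=\frac13$.

\subsection{Main results}
For $f\in L^1_\loc$ we set $Yf:=\partial_tf+\dv(Ff)-f\dv F$. The chain rule for $Y$ is not available at this level of regularity, so we include it in the notion of solution, in the form of an inequality.

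\begin{definition}\label{def}
Let $\Omega\subset\R^{N+1}$ be open. A function $u$ with $u,D_0u\in L^2_\loc(\Omega)$ is a \emph{dissipative solution} to \eqref{eq} if, for every convex $\Phi\in C^2(\R)$ with bounded second derivative,
\begin{equation}\label{diss}
Y\Phi(u)\le\dv_0\big(AD_0\Phi(u)\big)+\langle b,D_0\Phi(u)\rangle-\Phi''(u)\langle AD_0u,D_0u\rangle\quad\text{in }\mathcal D'(\Omega).
\end{equation}
\end{definition}

The choices $\Phi(s)=\pm s$ give the equation. If $F\in L^\infty_tW^{1,2}_{x,\loc}$, every weak solution is dissipative. In general, the class is closed under approximation of $F$, and the Cauchy problem is solvable in it (Appendix \ref{appA}).

A constant is called \emph{structural} if it depends only on $m_0,\dots,m_\kappa$, $\theta$, $\lambda$ and $\Lambda$. Suprema and infima are essential, $B_R$ is the Euclidean ball of $\R^N$, and $O_\sigma$ is the open $\sigma$-neighbourhood of a set $O\subset\R^{N+1}$, with $O_0=O$. We assume \textbf{(H1)}--\textbf{(H3)} throughout.

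\begin{theorem}[Local boundedness]\label{bdd}
Let $O$ be a bounded open set, $d\in(0,1]$ and $O_d\subset B_R\times\R$. Every dissipative solution $u$ in $O_d$ satisfies
\[
\sup_Ou^2\le Cd^{-\nu}\int_{O_d}u^2,
\]
where $\nu$ is structural and $C$ depends only on the structure and on $R$.
\end{theorem}

\begin{theorem}[Harnack inequality]\label{harnack}
Let $R\ge1$ and $0<t_1<t_2<t_3<t_4<1$, and set $\Q_-=B_R\times(t_1,t_2)$, $\Q_+=B_R\times(t_3,t_4)$. There exist $R_0$ and $C$, depending only on the structure, on $R$ and on $t_1,\dots,t_4$, such that every non-negative dissipative solution $u$ in $B_{R_0}\times(0,1)$ satisfies
\[
\sup_{\Q_-}u\le C\inf_{\Q_+}u .
\]
\end{theorem}

As a consequence we obtain density bounds for the associated stochastic system, in a range where uniqueness in law is not to be expected.

\begin{corollary}\label{sde}
Let $\dv F=0$ and let $W$ be a Brownian motion in $\R^{m_0}$. For every $x\in\R^N$ the system $dX_t=F(X_t,t)\,dt+\sqrt2\,dW_t$, $X_0=x$, has a weak solution whose law at each time $t\in(0,1)$ has a density. On every ball $B_R$ this density lies between two positive constants that depend only on the structure, $|x|$, $t$ and $R$.
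\end{corollary}

The next statement shows that the range $\alpha>0$ in \eqref{kin} cannot be enlarged, and that continuity cannot be added to the conclusions.

\begin{proposition}\label{sharp}
Consider \eqref{kin} with $m=2$ and $A=I$.
\begin{itemize}
\item[(i)] There is a family of smooth divergence-free fields $U$, bounded in $L^\infty\cap W^{1,2}$, for which the inequality of Theorem \ref{harnack} holds with no common constant.
\item[(ii)] For every $\alpha\in(0,\frac13)$ there are a divergence-free field $U(x)$ with finite $C^\alpha$ seminorm and a bounded dissipative solution with no continuous representative.
\end{itemize}
\end{proposition}

\begin{remark}
The constants in Theorem \ref{harnack} come from a compactness argument and are not explicit. We make no claim about the uniqueness of dissipative solutions, and we do not know whether the thresholds $(j-1)/i$ are optimal for $j\ge2$.
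\end{remark}

\subsection{Comparison with the literature and plan of the paper}
For measurable $A$ and linear $F$, local boundedness was proved in \cite{PP} and H\"older continuity in \cite{WZ}. Harnack inequalities were obtained in \cite{GIMV,GM,GI} for the kinetic equation and in \cite{AR,ADG} for an arbitrary step. Transport fields depending on the velocity alone are treated in \cite{Zhu}, and smooth vector fields in \cite{DH}. These works rely on a fundamental solution, on the Fourier transform in the position variable, or on the flow of $Y$. None of these tools is available under \textbf{(H3)}.

H\"older continuous transport fields have been studied in the theory of regularization by noise, with H\"older continuous diffusion and no assumption on $\dv F$. Chaudru de Raynal \cite{C} and Chaudru de Raynal and Menozzi \cite{CM} proved weak uniqueness when the exponents exceed $(2j-1)/(2i+1)$, which is $\beta_{ji}$ for $\theta=\frac12$, and gave counterexamples below these values. The Krylov estimates of \cite{CM} and the heat kernel bounds of \cite{CMPZ} are confined to the same subcritical range.

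For uniformly parabolic equations, incompressibility is known to give a Harnack inequality for certain supercritical drifts \cite{IKR,AD}, although continuity can be lost \cite{SVZ}. Chen and Ren \cite{CR} recently asked whether structural conditions restore a priori bounds for supercritical kinetic equations, and proved local boundedness for divergence-free drifts acting on the velocity. Such drifts are compensated by the diffusion. To our knowledge the question was open for drifts acting in the degenerate directions, both for boundedness and for the Harnack inequality. Theorems \ref{bdd} and \ref{harnack} answer it, and for \eqref{kin} they do so for all H\"older exponents.

We use several known ideas. Definition \ref{def} is close to the notions of sub-solution in \cite{GIMV,GM}. Spreading positivity through a logarithmic transform in a large cylinder goes back, for Kolmogorov equations, to \cite{WZ,GI,AR}. Rescaling around a Peano curve is in the spirit of \cite{CM}, and the last step is the argument of Bombieri and Giusti \cite{BG}. The new ingredients are Lemma \ref{transfer}, which transfers regularity along the chain by comparing the equation with a distant translate of itself, and Proposition \ref{expansion}, whose constants do not deteriorate when the rescaled diffusion vanishes.

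Section \ref{prelim} collects the notation and three elementary lemmas. Section \ref{moser} contains the Sobolev and Caccioppoli inequalities and the proof of Theorem \ref{bdd}. Section \ref{positivity} is devoted to the expansion of positivity, which is used in Section \ref{main} to prove Theorem \ref{harnack} and Corollary \ref{sde}. Existence of solutions is discussed in Appendix \ref{appA}, and Proposition \ref{sharp} is proved in Appendix \ref{appB}.

\section{Preliminaries}\label{prelim}

Let $\F$ be the class of fields satisfying \textbf{(H2)}--\textbf{(H3)}. If $F\in\F$, then
\begin{equation}\label{osc}
|F(x+y,t)-F(x,t)|\le C(1+|y|),\qquad|F(x,t)|\le C(1+|x|).
\end{equation}
By Carath\'eodory's theorem, through every point there passes a global, locally Lipschitz solution of $\dot X=F(X,t)$, in general not unique. The class $\F$ is invariant under translations in time, and under $F(x,t)\mapsto-F(x,1-t)$; in the latter case one uses in \textbf{(H2)} the vector $e$ associated with $-\xi$. We introduce the dilations
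\[
\delta_rx=(r^\theta x_0,r^{1+\theta}x_1,\dots,r^{\kappa+\theta}x_\kappa),\qquad\det\delta_r=r^Q,\quad Q=\sum_{j=0}^\kappa(j+\theta)m_j .
\]

\begin{lemma}\label{scaling}
Let $F\in\F$, $r\in(0,1]$, $\tau\in\R$, and let $X$ solve $\dot X=F(X,t)$. With $t=\tau+rs$, set
\[
\tilde f(y,s)=f(X(t)+\delta_ry,t),\qquad\tilde F(y,s)=r\delta_r^{-1}\big[F(X(t)+\delta_ry,t)-F(X(t),t)\big].
\]
Then $\tilde F\in\F$ and, if $\tilde Y$ is the corresponding operator,
\[
\tilde Y\tilde f=r\,\widetilde{Yf},\qquad D_j\tilde f=r^{j+\theta}\,\widetilde{D_jf}.
\]
\end{lemma}

\begin{proof}
The identities follow from the chain rule. They extend to distributions of the form considered here because the change of variables is locally bi-Lipschitz with constant Jacobian. The increments of $F_j$ are multiplied by $r^{-(j-1+\theta)}$ and those of $x_{j-1}$ by $r^{j-1+\theta}$, so \textbf{(H2)} is preserved. Finally $\tilde F(0,s)=0$, $|\dv\tilde F|\le r\Lambda$, and for $i\ge j-1$
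\[
r^{-(j-1+\theta)}\max\big\{r^{i+\theta}|y_i|,(r^{i+\theta}|y_i|)^{\beta_{ji}}\big\}\le\max\big\{|y_i|,|y_i|^{\beta_{ji}}\big\}.\qedhere
\]
\end{proof}

This rescaling multiplies $A$ by $r^{1-2\theta}$, so for $\theta<\frac12$ the diffusion disappears at small scales.

The symbol $*$ always denotes convolution in $x$. We write $\varphi_r=r^{-Q}\varphi\circ\delta_r^{-1}$, and we fix $0\le\rho\in C_c^\infty(B_1)$ with $\int\rho=1$.

\begin{lemma}\label{comm}
Let $F\in\F$, $\varphi\in C_c^\infty(B_K)$ and $f\in L^1_\loc$. Then
\[
|Y(f*\varphi)-(Yf)*\varphi|\le C_\varphi\,|f|*\mathbf 1_{B_K}.
\]
\end{lemma}

\begin{proof}
The difference on the left-hand side equals
\[
\int f(x-y,t)\Big[\langle F(x,t)-F(x-y,t),D\varphi(y)\rangle+\varphi(y)\dv F(x-y,t)\Big]dy,
\]
and the bracket is bounded by \eqref{osc} and \textbf{(H3)}.
\end{proof}

For compactly supported $f$ with $f,D_0f\in L^1(\R^{N+1})$ we define
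\[
\|f\|_\W=\|f\|_1+\|D_0f\|_1+\inf\big\{\|G\|_1+\|\mu\|:\ Yf=\dv_0G+\mu\big\},
\]
where $G\in L^1$ and $\mu$ is a signed measure with total variation $\|\mu\|$. A one-sided inequality is enough to control this norm.

\begin{lemma}\label{onesided}
Let $f,D_0f,G,g\in L^1$ have compact support, and assume that $Yf-\dv_0G\le g$ or $Yf-\dv_0G\ge g$. Then
\[
\|f\|_\W\le C\big(\|f\|_1+\|D_0f\|_1+\|G\|_1+\|g\|_1\big).
\]
\end{lemma}

\begin{proof}
The distribution $g-Yf+\dv_0G$ has a sign and compact support. It is therefore a measure, with total variation $|\int g+\int f\dv F|$.
\end{proof}

\section{Local boundedness for dissipative solutions}\label{moser}

\subsection{Sobolev inequality}
We first show that, at unit scale, the derivatives in one block are controlled by those in the preceding blocks, up to a small error.

\begin{lemma}\label{transfer}
Let $F\in\F$ and $h\in C_c^\infty(\R^{N+1})$, and set
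\[
M=\|Dh\|_1+\|D^2h\|_1+\|Yh\|_1+\|YDh\|_1 .
\]
For $1\le j\le\kappa$ and $S\ge1$ we have, with a structural constant $C$,
\[
\|D_jh\|_1\le\frac{CM}{S}+CS^2\sum_{i<j}\|D_ih\|_1 .
\]
\end{lemma}

\begin{proof}
By \eqref{osc}, the field $F*\rho$ is Lipschitz in $x$ and $|F*\rho-F|\le C$. It satisfies \textbf{(H2)} and the bounds on increments and divergence in \textbf{(H3)}. Replacing $F$ by $F*\rho$ changes $M$ at most by a structural factor, so we may assume that $Y$ has a flow $\Psi_s$ on $\R^{N+1}$. Since $\dv F$ is bounded, for $0\le s\le1$ we have
\begin{equation}\label{flow}
\|g\circ\Psi_s\|_1\le C\|g\|_1,\qquad g\circ\Psi_s-g=\int_0^s(Yg)\circ\Psi_\sigma\,d\sigma,
\end{equation}
the first for integrable $g$ and the second for smooth $g$.

Fix a unit vector $\xi\in\R^{m_j}$ and take $e$ from \textbf{(H2)}. Write $g^S(x,t)=g(x+Se,t)$ and $V=F^S-F$. Then
\[
V_i=0\ \text{ for }i>j,\qquad|V|\le CS,\qquad|V_j|\le\Lambda S,\qquad\langle V_j,\xi\rangle\ge\lambda S,
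\]
and $(Yg)^S=Yg^S+\langle V,Dg^S\rangle$ for smooth $g$. Put $P=D_jh^S$. Applying the last identity to $D_jh$ and to $h$, we obtain $\|YP\|_1\le CSM$ and
\begin{equation}\label{identity}
\langle V_j,P\rangle=(Yh)^S-Yh-Y(h^S-h)-\sum_{i<j}\langle V_i,D_ih^S\rangle .
\end{equation}

We average along the flow over the time $\tau=S^{-2}$, writing $\overline g=\tau^{-1}\int_0^\tau g\circ\Psi_s\,ds$. By \eqref{flow},
\[
\big\|\overline{Y(h^S-h)}\big\|_1\le C\tau^{-1}\|h^S-h\|_1\le CS^3\|D_{j-1}h\|_1
\]
and
\[
\big\|\overline{\langle V_j,P\rangle}-\langle\overline{V_j},P\rangle\big\|_1\le CS\tau\|YP\|_1\le CM .
\]
Hence \eqref{identity} gives
\[
\|\langle\overline{V_j},P\rangle\|_1\le CM+CS^3\sum_{i<j}\|D_ih\|_1 .
\]
We still have $|\overline{V_j}|\le\Lambda S$ and $\langle\overline{V_j},\xi\rangle\ge\lambda S$. Therefore $\langle\overline{V_j},P\rangle\ge\frac\lambda2S|P|$ wherever $P$ belongs to the cone
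\[
\Gamma_\xi=\big\{p\ne0:\ \big|p/|p|-\xi\big|\le\lambda/(2\Lambda)\big\}.
\]
Since $P$ is a translate of $D_jh$, the integral of $|D_jh|$ over $\{D_jh\in\Gamma_\xi\}$ obeys the asserted bound. A structural number of these cones covers $\R^{m_j}\setminus\{0\}$.
\end{proof}

From now on we set
\[
\gamma=3^{-\kappa}\theta,\qquad q=1+\frac{\gamma}{2Q}.
\]

\begin{theorem}[Sobolev type inequality]\label{sobolev}
Let $F\in\F$ and let $f$ have compact support, with $\|f\|_\W<\infty$. The following statements hold with structural constants.
\begin{itemize}
\item[(i)] $\|f-f*\rho_r\|_1\le Cr^\gamma\|f\|_\W$ for $0<r\le1$.
\item[(ii)] If $f\ge0$, then $\|f\|_q\le C\|f\|_\W$.
\item[(iii)] A sequence supported in a fixed compact set and bounded in the norm $\|\cdot\|_\W$ is relatively compact in $L^1$, even if the field $F\in\F$ varies along the sequence.
\end{itemize}
\end{theorem}

\begin{proof}
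We may assume that $Yf=\dv_0G+\mu$ and $\|f\|_1+\|D_0f\|_1+\|G\|_1+\|\mu\|\le1$.

(i) Let $\varphi\in C_c^\infty(\R^N)$. We rescale as in Lemma \ref{scaling}, around any integral curve, and put $\hat f=r^{Q+1}\tilde f$. Then $\|\hat f\|_1\le1$, $\|D_0\hat f\|_1\le r^\theta$ and $\tilde Y\hat f=\dv_0\hat G+\hat\mu$, with $\|\hat G\|_1\le r^{1-\theta}$ and $\|\hat\mu\|\le r$.

Let $h=\hat f*\varphi$. We have $\|D_0h\|_1\le C_\varphi r^\theta$ and $\|Dh\|_1+\|D^2h\|_1\le C_\varphi$. By Lemma \ref{comm}, applied with $\varphi$ and with its derivatives, $\tilde Yh$ and $\tilde YDh$ are measures of total variation at most $C_\varphi$. If $h^\varepsilon$ is a mollification of $h$ in time, then
\[
\tilde Yh^\varepsilon-(\tilde Yh)^\varepsilon=\langle\tilde F,Dh^\varepsilon\rangle-\langle\tilde F,Dh\rangle^\varepsilon\longrightarrow0\quad\text{in }L^1,
\]
and the same is true for $Dh$. Thus the conclusion of Lemma \ref{transfer} holds for $h$, with $M$ replaced by $C_\varphi$. Choosing $S=r^{-3^{-j}\theta}$ at the $j$-th step, we find by induction that $\|D_jh\|_1\le C_\varphi r^{3^{-j}\theta}$. In the original variables this gives
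\begin{equation}\label{block}
r^{j+\theta}\|D_j(f*\varphi_r)\|_1\le C_\varphi r^\gamma,\qquad0\le j\le\kappa .
\end{equation}
Now $r\partial_r\rho_r=-\sum_j(j+\theta)\,r^{j+\theta}\dv_j(x_j\rho)_r$. Hence \eqref{block} yields $\|\partial_r(f*\rho_r)\|_1\le Cr^{\gamma-1}$, and (i) follows by integration in $r$.

(ii) Integrating the equation for $f$ in $x$, we get $\int f(x,t)\,dx\le\|\mu\|+\Lambda\|f\|_1$ for a.e.\ $t$. Hence $f*\rho_r\le C_1r^{-Q}$, and (i) gives
\[
|\{f>2C_1r^{-Q}\}|\le Cr^{Q+\gamma},\qquad0<r\le1 .
\]
Thus $|\{f>s\}|\le Cs^{-1-\gamma/Q}$ for $s\ge2C_1$. Together with $\|f\|_1\le1$, this proves (ii).

(iii) For fixed $r$, Lemma \ref{comm} and \eqref{osc} show that the functions $f*\rho_r$ are bounded in $BV(\R^{N+1})$. They are therefore relatively compact in $L^1$, and (i) concludes the proof.
\end{proof}

\subsection{Caccioppoli inequality}
We treat convex and concave functions of the solution at the same time.

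\begin{lemma}\label{cacc}
Let $O$, $d$, $R$ and $u$ be as in Theorem \ref{bdd}. Let $\Phi\ge0$ be of class $C^2$ on a closed interval containing the range of $u$. Assume that $\Phi''$ is bounded and does not change sign, and that $(\Phi')^2\le K\Phi|\Phi''|$ for some $K\ge1$. Then, for $0\le\sigma'<\sigma\le d$,
\[
\int_{O_{\sigma'}}|\Phi''(u)||D_0u|^2+\|\Phi(u)\|_{L^q(O_{\sigma'})}\le\frac{CK}{(\sigma-\sigma')^2}\int_{O_\sigma}\Phi(u),
\]
where $C$ depends only on the structure and on $R$.
\end{lemma}

\begin{proof}
Set $\ell=\sigma-\sigma'$, $z=\Phi(u)$ and $H=|\Phi''(u)||D_0u|^2$, so that $|D_0z|^2\le KzH$. Take $\chi\in C_c^\infty(O_\sigma)$ with $0\le\chi\le1$, $\chi=1$ on $O_{\sigma'}$ and $|Y\chi|+|D_0\chi|\le C/\ell$. Let $\pm$ be the sign of $\Phi''$. We apply \eqref{diss} to a convex extension of $\pm\Phi$ and use Young's inequality:
\begin{align*}
\pm\big[Y(\chi^2z)-\dv_0(\chi^2AD_0z)\big]
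&\le-\lambda\chi^2H+C\ell^{-1}\chi\,(z+|D_0z|)\\
&\le-\tfrac\lambda2\chi^2H+CK\ell^{-2}z\,\mathbf 1_{\operatorname{supp}\chi}.
\end{align*}
The left-hand side has integral $\mp\int\chi^2z\dv F$. Hence $\int\chi^2H\le CK\ell^{-2}\int_{O_\sigma}z$, and then $\int\chi|D_0z|\le CK\ell^{-1}\int_{O_\sigma}z$ by the Cauchy--Schwarz inequality. By Lemma \ref{onesided}, $\|\chi^2z\|_\W\le CK\ell^{-2}\int_{O_\sigma}z$. It remains to apply Theorem \ref{sobolev}(ii).
\end{proof}

\subsection{Proof of Theorem \ref{bdd}}
Let $p\ge2$. Define $\Phi_n$ by $\Phi_n(0)=\Phi_n'(0)=0$ and $\Phi_n''(s)=\min\{p(p-1)|s|^{p-2},n\}$. Since $\Phi_n''$ is non-decreasing in $|s|$,
\[
\Phi_n'(s)^2=2\int_0^s\Phi_n'\Phi_n''\le2\Phi_n(s)\Phi_n''(s).
\]
Lemma \ref{cacc} with $K=2$ and monotone convergence give
\begin{equation}\label{reverse}
\big\||u|^p\big\|_{L^q(O_{\sigma'})}\le C(\sigma-\sigma')^{-2}\big\||u|^p\big\|_{L^1(O_\sigma)},
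\end{equation}
with $C$ independent of $p$. We iterate \eqref{reverse} with exponents $pq^i$ and radii $\sigma'+2^{-i}(\sigma-\sigma')$, $i\ge0$. Since $\sum_iq^{-i}=q/(q-1)$ and $\sum_iiq^{-i}<\infty$, we obtain
\begin{equation}\label{sup}
\sup_{O_{\sigma'}}|u|^p\le C(\sigma-\sigma')^{-\nu}\int_{O_\sigma}|u|^p,\qquad\nu=\frac{2q}{q-1}.
\end{equation}
The case $p=2$ is the theorem.\hfill$\square$

\begin{remark}\label{powers}
Suppose that $u$ is bounded above and below by positive constants in $O_d$. Then Lemma \ref{cacc} applies to $\Phi(s)=s^p$ for every $p\ne0,1$, with $K=\max\{1,|p/(p-1)|\}$. This quantity is bounded on the set $\{\pm q^{i+1/2}:i\in\mathbb Z\}$, which is invariant under multiplication by $q$. Hence \eqref{sup} holds for all $p$ in this set, with a constant independent of $p$ and of the bounds on $u$.
\end{remark}

\section{Expansion of positivity}\label{positivity}

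Since the diffusion degenerates under rescaling, we work in a class of functions whose definition involves no ellipticity.

\begin{definition}
Given $F\in\F$ and a real number $n\ge1$, we write $f\in\Sc_n(\Omega)$ if $0\le f\le1$, $D_0f\in L^2_\loc(\Omega)$, and there is a field $G$ with $|G|\le\Lambda|D_0f|$ such that
\begin{equation}\label{Sn}
Yf\ge\dv_0G+n|D_0f|^2-\frac1n\quad\text{in }\mathcal D'(\Omega).
\end{equation}
\end{definition}

Let $\phi(s)=1/(1+e^{-s})$. Then $1-\phi(s)=\phi(-s)$ and $|\phi''|\le\phi'\le\frac14$. We set $L_1=\max\{2,1/\lambda,\Lambda^2/(4\lambda)\}$.

\begin{lemma}\label{logt}
\begin{itemize}
\item[(i)] Let $u$ be a dissipative solution in $\Omega$ with $\inf u>0$. Then
\[
\phi\Big(\frac{\log u-k}{L_1n}\Big)\in\Sc_n(\Omega)\qquad\text{for all }k\in\R,\ n\ge1 .
\]
\item[(ii)] In the notation of Lemma \ref{scaling}, if $f\in\Sc_{n/r}$ for the field $F$, then $\tilde f\in\Sc_n$ for the field $\tilde F$.
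\item[(iii)] If $f\in\Sc_n$ for the field $F$, then $1-f(x,1-t)\in\Sc_n$ for the field $-F(x,1-t)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $L=L_1n$, $\Phi(s)=\phi((\log s-k)/L)$ and $f=\Phi(u)$. Since $L\ge2$,
\[
-\Phi''=\frac1{s^2}\Big(\frac{\phi'}L-\frac{\phi''}{L^2}\Big)\ge\frac{\phi'}{2Ls^2}\ge2L(\Phi')^2 .
\]
Applying \eqref{diss} to a convex extension of $-\Phi$ from $[\inf u,\infty)$, we get
\begin{align*}
Yf-\dv_0(AD_0f)&\ge2\lambda L|D_0f|^2-\Lambda|D_0f|\\
&\ge\lambda L|D_0f|^2-\frac{\Lambda^2}{4\lambda L}\ge n|D_0f|^2-\frac1n .
\end{align*}

(ii) Lemma \ref{scaling} gives
\[
\tilde Y\tilde f\ge\dv_0(r^{1-\theta}\tilde G)+nr^{-2\theta}|D_0\tilde f|^2-\frac{r^2}n,\qquad|r^{1-\theta}\tilde G|\le\Lambda r^{1-2\theta}|D_0\tilde f| .
\]
We conclude because $r\le1$ and $\theta\le\frac12$.

(iii) The new transport operator applied to $1-f(x,1-t)$ equals $(Yf)(x,1-t)$.
\end{proof}

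\begin{lemma}\label{energy}
Let $T\le1$ and $f\in\Sc_n(B_K\times(0,T))$. For $\chi\in C_c^\infty(B_K)$ and $0\le\zeta\in C_c^\infty(B_K\times(0,T))$ we have
\[
\int_0^T\!\!\int\chi^2|D_0f|^2\le\frac{C_\chi}n,\qquad\|\zeta f\|_\W\le C_\zeta .
\]
\end{lemma}

\begin{proof}
Test \eqref{Sn} with $\chi^2(x)\psi(t)$, where $\psi\in C_c^\infty(0,T)$, $0\le\psi\le1$ and $\int|\psi'|\le2$. Since $0\le f\le1$,
\[
n\iint\chi^2\psi|D_0f|^2\le C_\chi+2\Lambda\iint\psi|\chi||D_0\chi||D_0f| .
\]
Young's inequality and the limit $\psi\uparrow1$ give the first estimate. The second follows from it by Lemma \ref{onesided}, because
\[
Y(\zeta f)-\dv_0(\zeta G)\ge fY\zeta-\langle G,D_0\zeta\rangle-\zeta/n .\qedhere
\]
\end{proof}

\begin{proposition}[Expansion of positivity]\label{expansion}
For every $K\ge1$ and $\eta>0$ there is $n\ge2K$, depending only on $K$, $\eta$ and the structure, with the following property. Let $F\in\F$, $T\in(0,1]$ and $f\in\Sc_n(B_n\times(0,T))$, and assume that
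\begin{equation}\label{initial}
\liminf_{\varepsilon\to0^+}\frac1\varepsilon\int_0^\varepsilon\!\!\int_{B_K}f\,dx\,dt\ge\eta .
\end{equation}
Then
\[
\Big|\Big\{f<\frac{\eta}{2|B_{2K}|}\Big\}\cap\big(B_K\times(0,T)\big)\Big|\le\eta .
\]
\end{proposition}

\begin{proof}
Suppose not. For every integer $n\ge2K$ there are then $F^n$, $T_n$, $f_n$ and $G_n$ that satisfy the assumptions and violate the conclusion. In particular $T_n\ge\eta/|B_K|$, and we may assume that $T_n\to T>0$. By Lemma \ref{energy}, the norms of $D_0f_n$ and $G_n$ in $L^2(B\times(0,T_n))$ tend to zero for every ball $B$. By the same lemma and Theorem \ref{sobolev}(iii), a subsequence of $f_n$ converges in $L^1_\loc(\R^N\times(0,T))$ to a function $f$ with $0\le f\le1$ and $D_0f=0$.

\smallskip
\emph{Step 1: $f$ does not depend on $x$.} Assume that $D_if=0$ for $i<j$; we prove that $D_jf=0$. Let $0\le\varphi\in C_c^\infty(\R^N)$, $h_n=f_n*\varphi$ and $h=f*\varphi$. By \eqref{Sn} and Lemma \ref{comm}, for every $y\in\R^N$ and all large $n$ we have, in $\mathcal D'(0,T_n)$,
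\begin{equation}\label{hn}
\partial_th_n(y,\cdot)+\langle F^n(y,\cdot),Dh_n(y,\cdot)\rangle\ge-C_\varphi-\varepsilon_n(y,\cdot).
\end{equation}
Here $C_\varphi$ does not depend on $y$, and $\varepsilon_n(y,\cdot)=|\dv_0G_n*\varphi|(y,\cdot)$ tends to zero in $L^1$, locally uniformly in $y$.

Fix $x\in\R^N$, a unit vector $\xi\in\R^{m_j}$ and $S\ge1$. Let $e_n\in\R^{m_{j-1}}$ be given by \textbf{(H2)} for $F^n$ and $\xi$, and take $y=y_n=x+Se_n$ in \eqref{hn}. Since $h$ does not depend on $x_{j-1}$,
\[
h_n(y_n,\cdot)\to h(x,\cdot),\qquad Dh_n(y_n,\cdot)\to Dh(x,\cdot)\qquad\text{in }L^1_\loc(0,T).
\]
The terms of index $i<j$ in the scalar product vanish in the limit. For $i>j$ we have $F^n_i(y_n,\cdot)=F^n_i(x,\cdot)$, which is bounded independently of $S$. Along a subsequence, $S^{-1}[F^n_j(y_n,\cdot)-F^n_j(x,\cdot)]$ has a weak-$*$ limit $E^S$ in $L^\infty(0,T)$, with $|E^S|\le\Lambda$ and $\langle E^S,\xi\rangle\ge\lambda$. We obtain
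\[
\partial_th(x,\cdot)+S\langle E^S,D_jh(x,\cdot)\rangle\ge-C\quad\text{in }\mathcal D'(0,T),
\]
with $C$ independent of $S$. We divide by $S$ and let $S\to\infty$ along a subsequence. This produces $E_\xi\in L^\infty(0,T)$ such that, almost everywhere,
\[
|E_\xi|\le\Lambda,\qquad\langle E_\xi,\xi\rangle\ge\lambda,\qquad\langle E_\xi,D_jh(x,\cdot)\rangle\ge0 .
\]
For a.e.\ $t$ these inequalities hold for all $\xi$ in a countable dense subset of the unit sphere. If $p=D_jh(x,t)\ne0$, a choice with $|\xi+p/|p||<\lambda/\Lambda$ gives $\langle E_\xi(t),p\rangle<0$, which is impossible. Hence $D_jh=0$, and $D_jf=0$ because $\varphi$ is arbitrary. By induction, $f=g(t)$.

\smallskip
\emph{Step 2: lower bound for $g$.} Take $\chi\in C_c^\infty(B_{2K})$ with $0\le\chi\le1$ and $\chi=1$ on $B_K$. By \eqref{Sn} and \eqref{initial}, for a.e.\ $t<T$ and all large $n$,
\[
\int f_n(x,t)\chi\,dx\ge\eta+\int_0^t\!\!\int\Big[f_n\dv(\chi F^n)-\langle G_n,D_0\chi\rangle-\frac\chi n\Big].
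\]
The functions $\dv(\chi F^n)$ are uniformly bounded and have zero integral in $x$. We may therefore replace $f_n$ by $f_n-g$ in the double integral, which then tends to zero. Thus $g\ge\eta/|B_{2K}|$ a.e. Since $f_n\to g$ in measure on $B_K\times(0,T)$ and $T_n\to T$, the conclusion of the proposition holds for $f_n$ when $n$ is large. This is a contradiction.
\end{proof}

\section{Proof of the main results}\label{main}

In this section the constants may also depend on $R$ and $t_1,\dots,t_4$. We set $d=\frac18\min\{t_1,t_3-t_2,1-t_4\}$ and
\begin{gather*}
\Q_-^*=B_{R+1}\times(t_1-d,t_2+d),\qquad\Q_+^*=B_{R+1}\times(t_3-d,t_4+d),\\
\Q_0=B_1\times(t_2+3d,t_3-3d).
\end{gather*}

\subsection{Logarithmic estimate}
Expanding positivity at scale $r$ costs $C/r$ in the value of $\log u$, so we cannot start from arbitrarily small scales. Theorem \ref{sobolev}(i) allows us to start from a scale that is a power of the measure of the level set.

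\begin{proposition}\label{logest}
There are $R_0$ and $C$ with the following property. Let $u$ be a dissipative solution in $B_{R_0}\times(0,1)$ with $\inf u>0$, let $w=\log u$, and let $k_0$ be a median of $w$ on $\Q_0$. Then, for all $s>0$,
\[
|\{w>k_0+s\}\cap\Q_-^*|+|\{w<k_0-s\}\cap\Q_+^*|\le Cs^{-\gamma}.
\]
\end{proposition}

\begin{proof}
We use only that $w\in L^1_\loc$ and that
\[
f_{k,n}:=\phi\Big(\frac{w-k}{L_1n}\Big)\in\Sc_n\qquad\text{for all }k\in\R,\ n\ge1,
\]
which is Lemma \ref{logt}(i). By Lemma \ref{logt}(iii), the function $-w(x,1-t)$ has the same properties for the reversed field. It is therefore enough to estimate the first term.

Let $\omega=|\{w>k\}\cap\Q_-^*|>0$. We must prove that $k\le k_0+C\omega^{-1/\gamma}$. Call $\tau$ a \emph{good time} if it is a Lebesgue point of $t\mapsto w(\cdot,t)\in L^1_\loc$; almost every time is good. Set $c_1=(8|B_1|\|\rho\|_\infty)^{-1}\le\frac18$. We say that $P(l,x,\tau,r)$ holds if $\tau$ is good and
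\[
|\{w(\cdot,\tau)\ge l\}\cap(x+\delta_rB_1)|\ge c_1|\delta_rB_1| .
\]
By \eqref{osc} there is $C_1$ such that integral curves starting in $B_{R+2}$ move by at most $C_1r$ in a time $r\le1$. We put $r_*=\min\{d/2,1/(2C_1)\}$.

\smallskip
\emph{Step 1: the initial scale.} Let $f=f_{k,1}$. Take $\zeta\in C_c^\infty(B_{R+2}\times(0,1))$ with $0\le\zeta\le1$ and $\zeta=1$ on $\Q_-^*$. By Lemma \ref{energy} and Theorem \ref{sobolev}(i), we can choose $r_0=c\,\omega^{1/\gamma}\le r_*$, with a small constant $c$, so that
\[
\|\zeta f-(\zeta f)*\rho_{r_0}\|_1<\omega/4 .
\]
Since $\zeta f>\frac12$ on a subset of $\Q_-^*$ of measure $\omega$, there is $(x,\tau)\in\Q_-^*$, with $\tau$ good, at which $(\zeta f)*\rho_{r_0}>\frac14$. We may take $\rho$ even. The mean of $f(\cdot,\tau)$ on $x+\delta_{r_0}B_1$ is then at least $2c_1$, so $f(\cdot,\tau)\ge c_1$ on a fraction at least $c_1$ of this set. Hence $P(k-C,x,\tau,r_0)$ holds.

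\smallskip
\emph{Step 2: doubling the scale.} Let $x\in B_{R+2}$, $\tau<t_2+2d$ and $r\le r_*$. We claim that $P(l,x,\tau,r)$ implies $P(l-C/r,x',\tau',2r)$ for some $x'$ and $\tau'$ with $|x'-x|\le C_1r$ and $\tau<\tau'<\tau+r$.

Let $K=2^{\kappa+1}$, so that $\delta_2B_1\subset B_K$, and let $\eta=c_1|B_1|/2$. Take $n$ from Proposition \ref{expansion} and require $R_0\ge R+3+n$. We rescale $f=f_{l,n/r}$ as in Lemma \ref{scaling}, around an integral curve with $X(\tau)=x$. By Lemma \ref{logt}(ii), $\tilde f\in\Sc_n(B_n\times(0,1))$. Moreover $\tilde f(\cdot,0)\ge\frac12$ on a subset of $B_1$ of measure at least $2\eta$. Since $\tau$ is good and $X$ is continuous, \eqref{initial} holds.

Proposition \ref{expansion} now gives $\tilde f\ge\eta':=\eta/(2|B_{2K}|)$ in $\delta_2B_1\times(0,1)$, outside a set of measure at most $\eta\le|\delta_2B_1|/16$. We can thus choose $s\in(0,1)$ such that $\tau'=\tau+rs$ is good and $\tilde f(\cdot,s)\ge\eta'$ on at least half of $\delta_2B_1$. At the corresponding points,
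\[
w\ge l+\frac{L_1n}r\,\phi^{-1}(\eta')\ge l-\frac Cr .
\]
The claim follows with $x'=X(\tau')$.

\smallskip
\emph{Step 3: conclusion.} Starting from Step 1, we apply Step 2 with $r=r_0,2r_0,4r_0,\dots$ as long as $r\le r_*$. These radii add up to at most $2r_*$, so the centres stay in $B_{R+2}$ and the times stay below $t_2+2d$. The losses $C/r$ add up to at most $2C/r_0$. The final radius lies in $(r_*,2r_*]$. We have therefore found a good time $\tau<t_2+2d$ and a level $l\ge k-C/r_0$ such that
\[
|\{w(\cdot,\tau)\ge l\}\cap B_{R+3}|\ge c_1r_*^Q|B_1|=:2c_2 .
\]
Let $n'$ be given by Proposition \ref{expansion} for $K=R+3$ and $\eta=\min\{c_2,|\Q_0|/4\}$, and require $R_0\ge n'$. Applying that proposition to $f_{l,n'}$ on the time interval $(\tau,1)$, we find that $w\ge l-C$ on at least three quarters of $\Q_0$. Hence
\[
k_0\ge l-C\ge k-C/r_0=k-C\omega^{-1/\gamma}.\qedhere
\]
\end{proof}

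\subsection{Harnack inequality and density bounds}

\begin{proof}[Proof of Theorem \ref{harnack}]
Replacing $u$ by $u+\varepsilon$, we may assume that $\inf u>0$. Let $k_0$ be as in Proposition \ref{logest}. We consider the two cases
\[
(O,z)=(\Q_-,\ \log u-k_0)\qquad\text{and}\qquad(O,z)=(\Q_+,\ k_0-\log u).
\]
It suffices to prove that $\sup_Oz\le C$ in both. By Theorem \ref{bdd}, $z$ is bounded in $O_d$. By Proposition \ref{logest} and Remark \ref{powers},
\[
|\{z>s\}\cap O_d|\le Cs^{-\gamma},\qquad\sup_{O_{\sigma'}}e^{pz}\le C(\sigma-\sigma')^{-\nu}\int_{O_\sigma}e^{pz},
\]
for $s>0$, $0\le\sigma'<\sigma\le d$ and $p=q^{i+1/2}$, $i\in\mathbb Z$. We adapt the argument of \cite{BG} to the exponent $\gamma$.

Set $M(\sigma)=\sup_{O_\sigma}z_+$ and suppose that $M=M(\sigma)\ge2$. Choose $p$ of the above form with $p\le2\gamma M^{-1}\log M<qp$. Then $e^{pM/2}\le M^\gamma$. Splitting the integral at the level $M/2$, we get
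\[
\int_{O_\sigma}e^{pz}\le|O_d|e^{pM/2}+CM^{-\gamma}e^{pM}\le Ce^{pM/2}.
\]
Hence, for some $C_2\ge1$,
\[
M(\sigma')\le\frac M2+\frac{qM}{2\gamma\log M}\log\big(C_2(\sigma-\sigma')^{-\nu}\big).
\]
If $C_2(\sigma-\sigma')^{-\nu}\le M^{\gamma/(2q)}$, the right-hand side is at most $\frac34M$. Otherwise $M\le C(\sigma-\sigma')^{-\nu'}$, where $\nu'=2q\nu/\gamma$. In all cases, including $M<2$,
\[
M(\sigma')\le\tfrac34M(\sigma)+C(\sigma-\sigma')^{-\nu'}.
\]
We iterate this along $\sigma_i=d(1-a^i)$, where $a\in(0,1)$ satisfies $a^{\nu'}>\frac34$. Since $M(d)<\infty$, we obtain $M(0)\le C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sde}]
Let $F^n$ be standard mollifications of $F$ in $(x,t)$. They are divergence free and belong to $\F$ after a fixed enlargement of $\Lambda$. By \textbf{(H2)} the matrices $D_{j-1}F^n_j$ are surjective, so the derivatives in $x_0$ and $\partial_t+\langle F^n,D\rangle$ generate a Lie algebra of full rank. By H\"ormander's theorem \cite{H}, the solution $X^n$ of the system with drift $F^n$ has a density $p_n$ that is smooth for $t>0$. It solves $\partial_tp_n+\langle F^n,Dp_n\rangle=\Delta_0p_n$.

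By \eqref{osc}, the laws of $X^n$ on $C([0,1];\R^N)$ are tight. In particular, for large $R$,
\[
\tfrac12\le\int_{B_R}p_n(y,t)\,dy\le1\qquad\text{for all }n\text{ and }t\in(0,1).
\]
Thus $\sup_{\Q_-}p_n\ge1/(2|B_R|)$ and $\inf_{\Q_+}p_n\le1/|B_R|$ for any choice of $t_1,\dots,t_4$. Given $t$, we apply Theorem \ref{harnack} once with $t\in(t_1,t_2)$ and once with $t\in(t_3,t_4)$. This yields $C^{-1}\le p_n(\cdot,t)\le C$ on $B_R$. Since $F^n\to F$ in $L^1(0,1;C(\overline B))$ for every ball $B$, any limit point of the laws is a weak solution, and it inherits these bounds.
\end{proof}

\appendix

\section{Existence and stability of dissipative solutions}\label{appA}

\begin{proposition}\label{exist}
\begin{itemize}
\item[(i)] If $F\in L^\infty_tW^{1,2}_{x,\loc}$, every distributional solution to \eqref{eq} with $u,D_0u\in L^2_\loc$ is dissipative.
\item[(ii)] Let $F^n,F\in\F$ with $F^n\to F$ in $L^1_\loc$. Let $u_n$ be dissipative solutions for the fields $F^n$ and fixed $A$, $b$, bounded in $L^2_\loc(\Omega)$. Then a subsequence converges in $L^2_\loc(\Omega)$ to a dissipative solution for the field $F$.
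\item[(iii)] For every $u_0\in L^2(\R^N)$ there is a dissipative solution $u\in L^\infty(0,1;L^2(\R^N))$ that takes the datum $u_0$ in the sense of distributions. It can be chosen non-negative if $u_0\ge0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $u^\varepsilon$ be a standard isotropic mollification of $u$ in $x$. Since $F\in L^\infty_tW^{1,2}_{x,\loc}$ and $u\in L^2_\loc$, the commutator lemma of DiPerna and Lions \cite[Lemma II.1]{DL} gives $Yu^\varepsilon-(Yu)^\varepsilon\to0$ in $L^1_\loc$. Applying the chain rule to $u^\varepsilon$ and letting $\varepsilon\to0$, we obtain \eqref{diss} with equality when $\Phi'$ and $\Phi''$ are bounded. The general case follows by truncating $\Phi''$.

(ii) By Theorem \ref{bdd} and Lemma \ref{cacc}, $u_n$ is bounded in $L^\infty_\loc$ and $D_0u_n$ in $L^2_\loc$. The equation then bounds $\|\zeta u_n\|_\W$ for every cut-off function $\zeta$. By Theorem \ref{sobolev}(iii), a subsequence converges a.e.\ and in $L^2_\loc$ to some $u$. Moreover $\dv F^n\to\dv F$ weakly-$*$, and
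\[
D_0\Phi(u_n)\rightharpoonup D_0\Phi(u),\qquad\sqrt{\Phi''(u_n)}\,D_0u_n\rightharpoonup\sqrt{\Phi''(u)}\,D_0u\qquad\text{in }L^2_\loc .
\]
Hence \eqref{diss} passes to the limit, the last term by lower semicontinuity.

(iii) Let $F^n$ be mollifications of $F$ in $x$. Add $\varepsilon\Delta u$ to the right-hand side of \eqref{eq} and solve the Cauchy--Dirichlet problem in $B_{1/\varepsilon}\times(0,1)$. Since $b$ and $\dv F^n$ are bounded, the energy estimate controls the solution in $L^\infty_tL^2_x$ and its gradient $D_0$ in $L^2$, uniformly in $\varepsilon$ and $n$. The maximum principle preserves non-negativity. A weak limit as $\varepsilon\to0$ solves the problem with drift $F^n$ and is dissipative by (i). We conclude by (ii).
\end{proof}

\section{Proof of Proposition \ref{sharp}}\label{appB}

\emph{(i) A small vortex.} Let $J$ be the rotation of $\R^2$ by $\pi/2$, and let $V\in C_c^\infty(\R^2;\R^2)$ be divergence free with $V(x)=Jx$ for $|x|\le2$. For a large constant $M$ and $\ell\in(0,1)$, set $U_\ell(x)=MV(x/\ell)$. These fields are bounded in $L^\infty\cap W^{1,2}$ as $\ell\to0$. Take a smooth $\chi\ge0$ with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$, and define
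\[
\psi(v,x)=\chi\big(|p|^2+|v/M|^2\big),\qquad p=\frac x\ell-\frac{Jv}M .
\]
On the support of $\psi$ we have $|x|\le2\ell$ and $v+U_\ell=MJp$. Therefore $\langle v+U_\ell,D_x\psi\rangle=0$. Moreover $|\Delta_v\psi|\le CM^{-2}\le\frac12$, for $M$ large and independent of $\ell$.

Let $u\ge0$ be the bounded solution with datum $\psi$. The maximum principle gives $|u-\psi|\le t/2$, so $\sup_{\Q_-}u\ge\frac12$. On the other hand $\iint u\,dv\,dx=\iint\psi\,dv\,dx\le C\ell^2$ at all times, so $\inf_{\Q_+}u\le C\ell^2$.

\medskip
\emph{(ii) A hyperbolic point.} This is an incompressible version of the Peano example in \cite{C}, in the spirit of \cite{SVZ}. After the reflection $x\mapsto-x$, we may consider
\[
\partial_tu=\langle v+U,D_xu\rangle+\Delta_vu .
\]
Write $x=(y,z)$. Let $\zeta\in C_c^\infty(\R)$ be even and equal to $1$ on $[-1,1]$, and set
\[
H(y,z)=z\,\sgn(y)|y|^\alpha\zeta(z/y),\qquad U=(\partial_zH,-\partial_yH).
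\]
The field $U$ is odd, divergence free, homogeneous of degree $\alpha$ and smooth away from the origin. In the cone $\{|z|\le y\}$ it equals $(y^\alpha,-\alpha zy^{\alpha-1})$. Multiplying $H$ by a radial cut-off at scale $1/n$, we obtain smooth, odd, divergence-free fields $U^n$ that have uniformly bounded $C^\alpha$ seminorms and agree with $U$ for $|x|\ge2/n$.

Let $(y_t,z_t)$ solve $\dot x_t=v+\sqrt2W_t+U^n(x_t)$ with $x_0=(y,z)$, and put $u_n(v,x,t)=\mathbb P(y_t>0)$. This is a bounded solution for the field $U^n$, smooth for $t>0$ by \cite{H}. By Proposition \ref{exist}(ii), a subsequence converges a.e.\ to a dissipative solution $u$ for the field $U$.

Since $\alpha/(1-\alpha)<\frac12$, there is $T>0$ such that the event
\[
\sqrt2\,|W_t|\le\tfrac18\big((1-\alpha)t/2\big)^{\alpha/(1-\alpha)}\qquad\text{for all }t\le T
\]
has probability at least $\frac34$. Let the initial point belong to the open set
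\[
\Sigma=\{(v,y,z):\ |z|<y,\ |v|<y^\alpha/8\},
\]
let $n>2/y$, and let $\underline y(t)=(y^{1-\alpha}+(1-\alpha)t/2)^{1/(1-\alpha)}$, which solves $\dot{\underline y}=\underline y^\alpha/2$. On the above event, $|v+\sqrt2W_t|\le\underline y(t)^\alpha/4$ for $t\le T$. As long as $y_t\ge\underline y(t)$ and $|z_t|\le y_t$, we therefore have $\dot y_t\ge\frac34y_t^\alpha>\dot{\underline y}(t)$, and
\[
\frac d{dt}\big(y_t-|z_t|\big)\ge\Big(\frac12+\alpha\Big)y_t^\alpha>0\qquad\text{whenever }|z_t|=y_t .
\]
The trajectory cannot leave this region before time $T$. Hence $u\ge\frac34$ a.e.\ in $\Sigma\times(0,T)$ and, by symmetry, $u\le\frac14$ a.e.\ in $(-\Sigma)\times(0,T)$. The origin belongs to the closures of both $\Sigma$ and $-\Sigma$, so $u$ has no continuous representative.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{AD} D. Albritton, H. Dong, \emph{Regularity properties of passive scalars with rough divergence-free drifts}, Arch. Ration. Mech. Anal. 247 (2023).

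\bibitem{ADG} F. Anceschi, H. Dietert, J. Guerand, A. Loher, C. Mouhot, A. Rebucci, \emph{Poincar\'e inequality and quantitative De Giorgi method for hypoelliptic operators}, arXiv:2401.12194.

\bibitem{AR} F. Anceschi, A. Rebucci, \emph{A note on the weak regularity theory for degenerate Kolmogorov equations}, J. Differential Equations 341 (2022).

\bibitem{BG} E. Bombieri, E. Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. 15 (1972).

\bibitem{C} P.-E. Chaudru de Raynal, \emph{Weak well posedness for hypoelliptic stochastic differential equation with singular drift: a sharp result}, arXiv:1606.05458.

\bibitem{CM} P.-E. Chaudru de Raynal, S. Menozzi, \emph{Regularization effects of a noise propagating through a chain of differential equations: an almost sharp result}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{CMPZ} P.-E. Chaudru de Raynal, S. Menozzi, A. Pesce, X. Zhang, \emph{Heat kernel and gradient estimates for kinetic SDEs with low regularity coefficients}, arXiv:2203.11515.

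\bibitem{CR} Z. Chen, C. Ren, \emph{Kinetic Fokker--Planck equations with drifts in a supercritical range}, arXiv:2609.02385.

\bibitem{DH} H. Dietert, J. Hirsch, \emph{Regularity for rough hypoelliptic equations}, arXiv:2209.08077.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot, A. Vasseur, \emph{Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019).

\bibitem{GI} J. Guerand, C. Imbert, \emph{Log-transform and the weak Harnack inequality for kinetic Fokker--Planck equations}, J. Inst. Math. Jussieu 22 (2023).

\bibitem{GM} J. Guerand, C. Mouhot, \emph{Quantitative De Giorgi methods in kinetic theory}, J. \'Ec. polytech. Math. 9 (2022).

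\bibitem{H} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).

\bibitem{IKR} M. Ignatova, I. Kukavica, L. Ryzhik, \emph{The Harnack inequality for second-order parabolic equations with divergence-free drifts of low regularity}, Comm. Partial Differential Equations 41 (2016).

\bibitem{PP} A. Pascucci, S. Polidoro, \emph{The Moser's iterative method for a class of ultraparabolic equations}, Commun. Contemp. Math. 6 (2004).

\bibitem{SVZ} L. Silvestre, V. Vicol, A. Zlato\v s, \emph{On the loss of continuity for super-critical drift-diffusion equations}, Arch. Ration. Mech. Anal. 207 (2013).

\bibitem{WZ} W. Wang, L. Zhang, \emph{The $C^\alpha$ regularity of weak solutions of ultraparabolic equations}, Discrete Contin. Dyn. Syst. 29 (2011).

\bibitem{Zhu} Y. Zhu, \emph{Velocity averaging and H\"older regularity for kinetic Fokker--Planck equations with general transport operators and rough coefficients}, SIAM J. Math. Anal. 53 (2021).

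\end{thebibliography}

\end{document}
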